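\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\GW}{\mathcal{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\CH}{CH}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}

\begin{document}
\title{Curves with at most one node and modular forms of weight $2g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\ge 2$, we identify the top tautological group of the moduli space of stable curves of genus $g$ with at most one node: it is the space of elliptic modular forms of weight $2g$, enlarged by the derivative of one Eisenstein series.
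\end{abstract}

\maketitle

\section{Introduction}

The moduli space $\M_g$ is expected to resemble a projective variety of dimension $g-2$. The strongest form of this expectation is Looijenga's conjecture that $g-1$ affine open subsets suffice to cover it (\cite{FabLoo}, Conjecture~11.3), which Fontanari and Pascolutti \cite{FonPas} verified for $g\le 5$. In arbitrary genus, the evidence includes Diaz's bound $g-2$ for the dimension of complete subvarieties \cite{Diaz}, and the theorem of Looijenga and Faber that the tautological ring of $\M_g$ ends in degree $g-2$ with a group of rank one \cite{Loo}, \cite{Fab}. Thus tautological classes of degree $g-1$ come from the boundary. The next question is which classes the boundary divisors contribute in this critical degree, and how different divisors are related.

We answer it in every genus. Let $\V_g\subset\Mb_g$ be the open locus of curves with at most one node, and let
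\[
\xi_0\colon \Mb_{g-1,2}\to\Mb_g,\qquad \xi_h\colon\Mb_{h,1}\times\Mb_{g-h,1}\to\Mb_g\quad(1\le h\le g-1)
\]
be the gluing maps. Let $\sigma_h$ be the multiple of $\psi^{h-1}$ on $\Mb_{h,1}$ such that $\int\sigma_h\lambda_h\lambda_{h-1}=1$. With $\pi$ the map forgetting a point, put
\[
y_0=\xi_{0*}\pi^*\sigma_{g-1},\qquad y_h=y_{g-h}=\xi_{h*}(\sigma_h\otimes\sigma_{g-h})\quad(1\le h\le g-1).
\]
Write $\Mod_k$ for the space of modular forms of weight $k$ for $\mathrm{SL}_2(\Z)$ with rational coefficients, $D$ for $q\,d/dq$, and
\[
E_k=1-\frac{2k}{B_k}\sum_{n\ge1}\sum_{d\mid n}d^{k-1}q^n\qquad(k=2,4,6,\dots).
\]

\begin{Theorem}\label{main}
Let $g\ge2$. Then $R^i(\V_g)=0$ for $i\ge g$. The group $R^{g-1}(\V_g)$ is spanned by $y_0,\dots,y_{\lfloor g/2\rfloor}$ and injects into cohomology. There is an isomorphism
\[
\Phi\colon R^{g-1}(\V_g)\xrightarrow{\ \sim\ }\Mod_{2g}\oplus\ \Q\,DE_{2g-2}
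\]
such that
\[
\Phi(y_0)=-DE_{2g-2},\qquad \Phi(y_h)=E_{2h}E_{2g-2h},\qquad \Phi(\lambda_{g-1})=\gamma_gE_{2g},
\]
where $1\le h\le g-1$ and $\gamma_g=\int_{\Mb_g}\lambda_g\lambda_{g-1}\lambda_{g-2}>0$.
\end{Theorem}

So a linear relation holds among these cycles exactly when it holds among the corresponding $q$-series. For $g=2$, Mumford's relation $10\lambda=\delta_0+2\delta_1$ becomes Ramanujan's equation $E_4=E_2^2-12DE_2$. From $g=6$ on, cusp forms appear. We give two applications, one to the cohomology of $\M_g$ and one extending Diaz's theorem.

\begin{Corollary}\label{odd}
The Hodge number of type $(g-1,g-1)$ of $H^{2g-3}(\M_g,\Q)$ is at least $\lfloor (g-1)/3\rfloor$.
\end{Corollary}

\begin{Corollary}\label{diaz}
A complete subvariety of $\V_g$ that misses $\delta_0$ and $\delta_1$ has dimension at most $g-2$.
\end{Corollary}

For $g=4$, Corollary~\ref{odd} recovers the class in $H^5(\M_4)$ found by Tommasi \cite{Tom}. We stress that we do not settle the covering conjecture, which to our knowledge is open for all $g\ge6$.

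Modular forms of weight $2g$ are known to arise as generating series of Noether--Lefschetz cycles on $\mathcal{A}_g$ \cite{GGI}, \cite{Yao}, and modular forms also enter the study of tautological relations for pointed curves of genus $2$ \cite{Pet}, \cite{CKPPPS}. In Theorem~\ref{main} they make up an entire tautological group. Our map $\Phi$ is a Hodge integral in the Gromov--Witten theory of an elliptic curve, of the kind studied in \cite{Pix}, \cite{ILPT}. The relations that make it injective come from double ramification cycles. They are a version, at the level of cycles, of the commutativity of two Hamiltonians in Buryak's hierarchy \cite{Bur}, and they turn out to be the period relations of Eichler and Shimura.

\section{Notation and preliminaries}

All moduli spaces are stacks over $\mathbb{C}$. Chow groups and cohomology have rational coefficients, and degrees of cycle classes are complex degrees. The tautological ring $R^*(U)$ of an open subset $U\subset\Mb_{g,n}$ is the image of $R^*(\Mb_{g,n})$ in $\CH^*(U)$. It is spanned by strata decorated with $\psi$ and $\kappa$ classes. We set
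\[
b_h=\frac{|B_{2h}|}{(2h)!}>0 .
\]

\begin{Theorem}\label{known}
Let $g\ge2$ and $h\ge1$.
\begin{enumerate}
\item $R^i(\M_{h,n})=0$ for $i\ge h$ and $n\ge1$ \textup{(\cite{Loo}, \cite{Ion}, \cite{FabPan})}.
\item For $n\ge1$, $R^{h-1}(\M_{h,n})$ is spanned by $\psi_1^{h-1},\dots,\psi_n^{h-1}$ \textup{(\cite{Loo}, \cite{BSZ}, \cite{KLLS})}.
\item Every monomial of degree at least $g-1$ in the $\kappa$ classes of $\Mb_g$ is a sum of push-forwards of tautological classes under the gluing maps \textup{(\cite{FabPan}, Proposition~2)}.
\item The class $\lambda_h\lambda_{h-1}$ pulls back to zero under every gluing map to $\Mb_{h,n}$, except those attaching a rational tail. For $i+j=h$,
\[
\int_{\Mb_{h,2}}\psi_1^i\psi_2^j\lambda_h\lambda_{h-1}=\frac{|B_{2h}|}{2^{2h-1}\,2h\,(2i-1)!!\,(2j-1)!!},
\]
where $(-1)!!=1$ \textup{(\cite{Fab}, \cite{BurSha})}.
\end{enumerate}
\end{Theorem}

Statement (2) is proved in cohomology in \cite{BSZ}. The upper bound in \cite{KLLS} uses only the $r$-spin relations, which hold in the Chow ring \cite{PPZ}. By (4) and the string equation, $\sigma_h$ is a positive multiple of $\psi^{h-1}$. By (2) and (4), every $u\in R^{h-1}(\Mb_{h,1})$ satisfies
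\begin{equation}\label{socle}
u=\Big(\int u\,\lambda_h\lambda_{h-1}\Big)\sigma_h\qquad\text{on }\M_{h,1}.
\end{equation}

Fix an elliptic curve $A$ with point class $\pt$. For $2g-2+n>0$ and $\gamma\in H^*(A^n)$ let
\[
\GW_g(\gamma)=\sum_{d\ge0}q^d\,\rho_*\big(\mathrm{ev}^*\gamma\cap[\Mb_{g,n}(A,d)]^{\mathrm{vir}}\big)\in H^*(\Mb_{g,n})[[q]],
\]
where $\rho$ forgets the map. The class $\GW_g(\pt)$ has degree $g$ and constant term $(-1)^g\lambda_g$. We use the splitting, unit and divisor axioms \cite{Beh}, together with two standard properties.

\begin{Remark}\label{translation}
The curve $A$ acts on stable maps by translation. For $n\ge1$ the virtual class is the product of $[A]$ with a class on a fibre of an evaluation map \textup{(see \cite{OkoPan}, \S5)}. Hence $\GW_g(\gamma)$ depends only on the push-forward of $\gamma$ to $A^n/A$.
\end{Remark}

\begin{Remark}\label{toplambda}
For $g\ge1$ we have $\lambda_g\GW_g(\gamma)=0$. For $d>0$, the pull-back of a nonzero differential on $A$ is a nowhere vanishing section of the Hodge bundle. For $d=0$, the claim follows from $\lambda_g^2=0$.
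\end{Remark}

We need only one evaluation. It is due to Pixton \cite{Pix}; see also \cite{ILPT}. Its genus one case is the classical count of isogenies.

\begin{Theorem}\label{pixton}
We have $\int_{\Mb_{1,1}}\GW_1(\pt)=-E_2/24$, and for $h\ge2$
\[
\int_{\Mb_{h,1}}\psi\,\lambda_{h-1}\lambda_{h-2}\,\GW_h(\pt)=(-1)^h(2h-2)\gamma_hE_{2h},
\]
where $(2h-2)\gamma_h=|B_{2h}B_{2h-2}|/(4h\,(2h-2)!)$.
\end{Theorem}

Next, let $\delta_{h,I}\subset\Mb_{g,n}$ be the divisor of curves with a node separating off genus $h$ and the markings in $I$. For integers $a=(a_1,\dots,a_n)$ with sum zero, put $a_I=\sum_{i\in I}a_i$ and
\[
\Theta(a)=\frac12\sum_ia_i^2\psi_i-\frac12\sum a_I^2\,\delta_{h,I},\qquad P_g(a)=\frac{\Theta(a)^g}{g!},
\]
where each separating divisor is counted once. Let
\[
N_{g,n}\subset R^*(\Mb_{g,n})
\]
be the ideal of push-forwards of tautological classes from $\Mb_{g-1,n+2}$, with $N_{0,n}=0$. These ideals are preserved by push-forward under forgetful and gluing maps, and $\lambda_gN_{g,n}=0$.

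\begin{Theorem}\label{theta}
$\Theta(a)^{g+1}\in N_{g,n}$.
\end{Theorem}

Indeed, Clader and Janda \cite{ClaJan} prove that Pixton's double ramification class vanishes in the Chow ring in degree $g+1$. This class is a sum over stable graphs. The trees contribute a nonzero multiple of $\Theta(a)^{g+1}$, and the other graphs contribute elements of $N_{g,n}$.

\begin{Remark}\label{split}
If $a_i=0$, then $\Theta(a)$ is pulled back under the map forgetting the $i$-th point. The pull-back of $\Theta(a)$ to $\delta_{h,I}$ is the sum of the classes $\Theta$ of the two factors, each branch of the node having the weight which makes the total weight on its side zero. Both facts follow from the usual pull-back rules for divisors. By Theorem~\ref{theta} on each factor, $\delta_{h,I}P_g$ is congruent modulo $N_{g,n}$ to the push-forward of $P_h\otimes P_{g-h}$.
\end{Remark}

From the theory of modular forms we need the following classical results of Eichler--Shimura and Rankin (see \cite{KohZag}, \S1).

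\begin{Theorem}\label{periods}
Let $g\ge2$.
\begin{enumerate}
\item The symmetric homogeneous polynomials $S(a,b)$ of degree $2g-2$ which are odd in each variable and satisfy
\[
S(a,b)+S(b,c)+S(c,a)=0\qquad\text{for }a+b+c=0
\]
form a space of dimension $\dim\Mod_{2g}-1$.
\item $\Mod_{2g}$ is spanned by $E_{2g}$ and the products $E_{2h}E_{2g-2h}$ with $2\le h\le g-2$.
\end{enumerate}
\end{Theorem}

We close this section by finding generators.

\begin{Lemma}\label{span}
We have $R^i(\V_g)=0$ for $i\ge g$, and $y_0,\dots,y_{\lfloor g/2\rfloor}$ span $R^{g-1}(\V_g)$. The degree $g-1$ part of $N_{g,0}$ restricts to $\Q y_0$.
\end{Lemma}

\begin{proof}
By Theorem~\ref{known}(3), tautological classes of degree $i\ge g-1$ are push-forwards of tautological classes of degree $i-1$ under the gluing maps. The preimages of $\V_g$ under these maps are $\M_{g-1,2}$ and $\M_{h,1}\times\M_{g-h,1}$. By Theorem~\ref{known}(1) and (2), tautological classes there vanish above degree $g-2$. In degree $g-2$ they are spanned by $\psi_1^{g-2},\psi_2^{g-2}$ in the first case, and by $\sigma_h\otimes\sigma_{g-h}$ in the second. Finally, $\psi_1^{g-2}$ and $\psi_2^{g-2}$ push forward to the same multiple of $y_0$ on $\V_g$.
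\end{proof}

\section{The main result}

We shall bound the dimension of $R^{g-1}(\V_g)$ from below and from above by independent arguments, and the two bounds will agree.

For the lower bound, we construct a series of classes on $\Mb_g$ which vanishes on all strata of codimension two. For $h\ge 1$ put
\[
\e_h=(-1)^h\lambda_{h-1}\GW_h(\pt)\ \text{ on }\Mb_{h,1},\qquad
\e'_h=(-1)^h\lambda_{h-1}\GW_h(\pt,\pt)\ \text{ on }\Mb_{h,2}.
\]

\begin{Lemma}\label{eps}
The class $\e_h$ pulls back to zero on every boundary divisor of $\Mb_{h,1}$. Moreover,
\[
\int\sigma_h\,\e_h=E_{2h},\qquad \int\pi^*\sigma_h\cdot\e'_h=DE_{2h}.
\]
\end{Lemma}

\begin{proof}
On a separating divisor of $\Mb_{h,1}$, both genera $i$ and $j$ are positive. There $\lambda_{h-1}$ becomes $\lambda_i\otimes\lambda_{j-1}+\lambda_{i-1}\otimes\lambda_j$, so $\e_h$ vanishes by the splitting axiom and Remark~\ref{toplambda}. On the nonseparating divisor, $\lambda_{h-1}$ becomes the top Hodge class in genus $h-1$, and the same argument applies if $h\ge2$. If $h=1$, the divisor is a point and $\e_1$ has degree one.

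Therefore $\int u\,\e_h$ depends only on the restriction of $u$ to $\M_{h,1}$. Apply \eqref{socle} to $u=\psi\lambda_{h-2}$, or to $u=1$ if $h=1$. Theorem~\ref{pixton} then gives the first integral. The second follows from the divisor axiom $\pi_*\e'_h=D\e_h$.
\end{proof}

\begin{Proposition}\label{lower}
There is a linear map $\Phi\colon\CH^{g-1}(\V_g)\to\Q[[q]]$ which vanishes on homologically trivial cycles and takes the values stated in Theorem~\ref{main}.
\end{Proposition}

\begin{proof}
Let $\pi_1,\pi_2\colon\Mb_{g,2}\to\Mb_{g,1}$ be the two forgetful maps. By Remark~\ref{translation}, $\GW_g(1,\pt)=\GW_g(\pt,1)$, that is, $\pi_1^*\GW_g(\pt)=\pi_2^*\GW_g(\pt)$. Multiply by $\pi_1^*\psi$ and apply $\pi_{2*}$. Since $\pi_{2*}\pi_1^*=\pi^*\pi_*$, we get
\[
(-1)^g\GW_g(\pt)=\pi^*F,\qquad\text{where}\quad F=\frac{(-1)^g}{2g-2}\,\pi_*\big(\psi\,\GW_g(\pt)\big).
\]
Put $\alpha=\lambda_{g-2}F$, a series of classes of degree $2g-2$ on $\Mb_g$. We claim that
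\begin{equation}\label{restr}
\xi_h^*\alpha=\e_h\otimes\e_{g-h}\quad(1\le h\le g-1),\qquad \xi_0^*\alpha=-\e'_{g-1}.
\end{equation}
As $\pi^*$ is injective, we may compute the restrictions of $F$ after adding a marked point.

For $\xi_h$, put this point on the side of genus $h$. The splitting axiom gives $\sum\GW_h(\pt,\gamma)\otimes\GW_{g-h}(\gamma^\vee)$, summed over the K\"unneth components of the diagonal. By Remark~\ref{translation}, only $\gamma^\vee=\pt$ contributes, and $\GW_h(\pt,1)=\GW_h(1,\pt)$. Thus
\[
\xi_h^*F=(-1)^g\,\GW_h(\pt)\otimes\GW_{g-h}(\pt).
\]
By Remark~\ref{toplambda}, the only term of $\xi_h^*\lambda_{g-2}$ which survives against this class is $\lambda_{h-1}\otimes\lambda_{g-h-1}$. This proves the first formula.

For $\xi_0$, label the extra point $0$ and the branches $1,2$. The splitting axiom gives $\GW_{g-1}(\pt_0\Delta_{12})$. The diagonal $\Delta_{12}$ is pulled back from $A^3/A$, so Remark~\ref{translation} lets us replace $\pt_0\Delta_{12}$ by $\pt_1\Delta_{12}=\pt_1\pt_2$. Hence $\xi_0^*F=(-1)^g\GW_{g-1}(\pt,\pt)$, and the second formula follows.

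Now consider the gluing map of a stable graph with two edges. If one edge separates, then $\alpha$ pulls back to zero by \eqref{restr} and Lemma~\ref{eps}. Otherwise there are two possibilities. The graph may have two vertices joined by both edges. Their genera are then positive with sum $g-1$, each term of $\lambda_{g-2}$ contains a top Hodge class, and Remark~\ref{toplambda} applies. Or the graph has one vertex, of genus $g-2$. Remark~\ref{toplambda} applies again if $g\ge3$, and for $g=2$ the degree of $\alpha$ exceeds $\dim\Mb_{0,4}$. So $\alpha$ pulls back to zero in every case.

These gluing maps are finite and cover $\Mb_g\setminus\V_g$. Hence
\[
\Phi(z)=\int_{\Mb_g}\overline z\,\alpha
\]
does not depend on the extension $\overline z$ of $z\in\CH^{g-1}(\V_g)$. If $z$ is homologically trivial, then the cohomology class of $\overline z$ is pushed forward under the same maps (\cite{Del}, Corollaire~8.2.8), so $\Phi(z)=0$. The values on $y_0$ and $y_h$ follow from \eqref{restr} and Lemma~\ref{eps}. The value on $\lambda_{g-1}$ is given by Theorem~\ref{pixton}.
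\end{proof}

We turn to the upper bound. The starting point is a relation with no term on the interior. It is a form of the splitting formulas in \cite{BSSZ}.

\begin{Lemma}\label{euler}
On $\Mb_{g,n+1}$, with markings $0,1,\dots,n$ and $a_1+\dots+a_n=0$, we have
\begin{equation}\label{star}
\sum_{h,I}(2h-1+|I|)\,a_I\,\delta_{h,I}\,P_g(0,a_1,\dots,a_n)\in N_{g,n+1}.
\end{equation}
The sum runs over the boundary divisors with $\emptyset\ne I\subset\{1,\dots,n\}$.
\end{Lemma}

\begin{proof}
Add a marking $n+1$. By Theorem~\ref{theta}, the polynomial
\[
t\mapsto\Theta(-t,a_1,\dots,a_n,t)^{g+1}
\]
is zero modulo $N_{g,n+2}$ at all integers, hence identically. Its derivative at $t=0$ gives
\[
\sum_{h,I}a_I\,\delta_{h,I\cup\{n+1\}}\cdot\pi^*P_g(0,a_1,\dots,a_n)\in N_{g,n+2}.
\]
Multiply by $\psi_{n+1}$ and forget the last point. The dilaton equation turns $\psi_{n+1}\delta_{h,I\cup\{n+1\}}$ into $(2h-1+|I|)\delta_{h,I}$, and into zero when $h=0$ and $|I|=1$.
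\end{proof}

We use \eqref{star} twice, first to compute a number and then to obtain a relation between cycles. Write $p_k=a_1^k+a_2^k+a_3^k$.

\begin{Lemma}\label{cubic}
For $h\ge1$ and $a_1+a_2+a_3=0$,
\begin{align*}
\int_{\Mb_{h,2}}P_h(a,-a)\,\lambda_h\lambda_{h-1}&=\frac{b_h}{2h}\,a^{2h},\\
\int_{\Mb_{h,4}}\psi_0^2\,P_h(0,a_1,a_2,a_3)\,\lambda_h\lambda_{h-1}&=\frac{b_h}{2}\,p_{2h}.
\end{align*}
\end{Lemma}

\begin{proof}
The only rational tail on $\Mb_{h,2}$ has total weight zero. So in the first integral we may replace $\Theta$ by $a^2(\psi_1+\psi_2)/2$. The formula follows from Theorem~\ref{known}(4), since $2^i\,i!\,(2i-1)!!=(2i)!$ and
\[
\sum_{i+j=h}\frac1{(2i)!\,(2j)!}=\frac{2^{2h-1}}{(2h)!}.
\]

Call the second integral $G(a_1,a_2,a_3)$. It is a symmetric homogeneous polynomial of degree $2h$. Take \eqref{star} in genus $h$ with $n=4$, and integrate it against $\psi_0^2\lambda_h\lambda_{h-1}$. Only divisors with a rational side contribute. If that side does not carry the marking $0$, its moduli space must be a point, so $|I|=2$. If it does, its moduli space must have dimension two, so $|I|=1$. Using Remark~\ref{split} and the first integral, we obtain
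\begin{equation}\label{four}
\sum_{1\le i<j\le4}(a_i+a_j)\,G(a_i+a_j,a_k,a_l)+b_h\sum_{i=1}^4a_i^{2h+1}=0
\end{equation}
whenever $a_1+\dots+a_4=0$. Here $\{k,l\}$ is the complement of $\{i,j\}$.

Let now $a_1+a_2+a_3=0$. Evaluate \eqref{four} at $(a_1-\frac t3,a_2-\frac t3,a_3-\frac t3,t)$ and differentiate at $t=0$. By Euler's formula, the three terms with $j=4$ contribute $(2+2h)G(a_1,a_2,a_3)$. Every other term is homogeneous of degree $2h+1$ in $t$ and a single $a_k$. By symmetry, these terms together contribute a multiple of $p_{2h}$. Hence $G=c\,p_{2h}$ for a constant $c$.

Substitute this into \eqref{four}. The powers $(a_i+a_j)^{2h+1}$ cancel in complementary pairs, and we are left with $(b_h-2c)\sum a_i^{2h+1}=0$. So $c=b_h/2$.
\end{proof}

\begin{Proposition}\label{upper}
Let $\varphi$ be a linear form on $R^{g-1}(\V_g)$ with $\varphi(y_0)=0$, and put
\[
S(a,b)=\sum_{h=1}^{g-1}b_hb_{g-h}\,\varphi(y_h)\,a^{2h-1}b^{2g-2h-1}.
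\]
Then for $a+b+c=0$ we have
\begin{multline}\label{three}
abc\,\big(S(a,b)+S(b,c)+S(c,a)\big)\\
=-\frac{S(1,1)}{2g+1}\,\big(a^{2g+1}+b^{2g+1}+c^{2g+1}\big).
\end{multline}
\end{Proposition}

\begin{proof}
Take \eqref{star} with $n=3$, multiply by $\psi_0^2$, forget all four markings and restrict to $\V_g$. The result has degree $g-1$ and lies in $\Q y_0$ by Lemma~\ref{span}. We compute its terms with Remark~\ref{split}.

The terms with $|I|=3$ vanish because $a_I=0$. Those with $h=g$ vanish because $\psi_0^2$ then lives on a rational component with at most four special points. For $h=0$ there remain the three terms with $|I|=2$. They add up to $-p_{2g+1}\,x$, where $x$ is the push-forward of $\psi_0^2P_g(0,1,-1)$.

For $1\le h\le g-1$, a term is $(2h-1+|I|)\,a_I\,\xi_{h*}(u\otimes v)$, where $u$ and $v$ are tautological classes on $\Mb_{h,1}$ and $\Mb_{g-h,1}$ of degrees $h-|I|$ and $g-h-2+|I|$. If $|I|=2$, then $v$ vanishes on $\M_{g-h,1}$ by Theorem~\ref{known}(1). If $I=\{i\}$, then \eqref{socle} and Lemma~\ref{cubic} give
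\[
u=\frac{b_h}{2h}\,a_i^{2h}\sigma_h,\qquad v=\frac{b_{g-h}}2\,p_{2g-2h}\,\sigma_{g-h}
\]
on the open parts. Summing all terms and applying $\varphi$, we find
\[
2\varphi(x)\,p_{2g+1}=\sum_{h=1}^{g-1}b_hb_{g-h}\,\varphi(y_h)\,p_{2h+1}\,p_{2g-2h}=\sum_{i,j=1}^3a_i^2a_j\,S(a_i,a_j).
\]
The polynomial $S$ is symmetric, and $a_ia_j(a_i+a_j)=-a_1a_2a_3$ for $i\ne j$. So the last sum equals
\[
S(1,1)\,p_{2g+1}-a_1a_2a_3\sum_{i<j}S(a_i,a_j).
\]
Hence the left side of \eqref{three} is $\mu\,(a^{2g+1}+b^{2g+1}+c^{2g+1})$ for a constant $\mu$. To find it, put $a=1$, $b=-1-c$ and compare the coefficients of $c$. This gives $S(1,1)=-(2g+1)\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The vanishing and spanning statements are Lemma~\ref{span}. That lemma also shows that a linear form $\varphi$ with $\varphi(y_0)=0$ is determined by its polynomial $S$. If moreover $S(1,1)=0$, then by Proposition~\ref{upper} the polynomial $S$ lies in the space of Theorem~\ref{periods}(1). We have imposed two linear conditions on $\varphi$, so
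\[
\dim R^{g-1}(\V_g)\le 2+(\dim\Mod_{2g}-1)=\dim\Mod_{2g}+1 .
\]

On the other hand, Proposition~\ref{lower} and Theorem~\ref{periods}(2) show that $\Phi(R^{g-1}(\V_g))$ contains $\Mod_{2g}$ and $DE_{2g-2}$. The latter series is not modular, so together they span a space of dimension $\dim\Mod_{2g}+1$. Thus $\Phi$ maps $R^{g-1}(\V_g)$ isomorphically onto this space. Since $\Phi$ kills homologically trivial cycles, $R^{g-1}(\V_g)$ injects into cohomology.
\end{proof}

\begin{Remark}
The first relations among the boundary classes are $y_2=y_1+2y_0$ in genus $4$, $2y_2=2y_1+3y_0$ in genus $5$, and $3y_2+2y_3=5y_1+6y_0$ in genus $6$. Mumford's relation extends to every genus as follows. The odd Jacobi theta function satisfies
\[
\theta_z/\theta=1/z-\sum_{h\ge1}b_hE_{2h}z^{2h-1},\qquad \theta_{zz}=-2D\theta .
\]
Compute the coefficient of $z^{2g-2}$ in $\theta_{zz}/\theta$ from each formula and apply $\Phi^{-1}$. This writes $\lambda_{g-1}$ on $\V_g$ as a positive combination of boundary classes:
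\[
\frac{(2g+1)b_g}{\gamma_g}\,\lambda_{g-1}=\frac{b_{g-1}}{g-1}\,y_0+\sum_{h=1}^{g-1}b_hb_{g-h}\,y_h .
\]
\end{Remark}

\begin{proof}[Proof of Corollary~\ref{odd}]
The divisor $Z=\V_g\setminus\M_g$ is smooth, so there is an exact sequence of mixed Hodge structures
\[
H^{2g-3}(\M_g)\to H^{2g-4}(Z)(-1)\to H^{2g-2}(\V_g).
\]
For $0\le h\le g/2$, the class $y_h$ is the image of an algebraic class $z_h$ on the corresponding connected component of $Z$. For $h\ge1$ we have $\sigma_h\neq0$ in $H^*(\M_{h,1})$, by Theorem~\ref{known}(4) and \cite{Del}, Corollaire~8.2.8. Hence $z_1,\dots,z_{\lfloor g/2\rfloor}$ are nonzero.

Since $y_0\ne0$, every nontrivial relation $\sum c_hy_h=0$ involves some $h\ge1$. Thus $(c_h)\mapsto\sum c_hz_h$ embeds the space of relations in the image of the first map, as classes of type $(g-1,g-1)$. By Theorem~\ref{main}, this space has dimension $\lfloor g/2\rfloor-\dim\Mod_{2g}=\lfloor(g-1)/3\rfloor$.
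\end{proof}

\begin{proof}[Proof of Corollary~\ref{diaz}]
Otherwise there is an irreducible complete $X\subset\V_g$ of dimension $g-1$ which misses $\delta_0$ and $\delta_1$. Integration over $X$ is a linear form $\varphi$ on $R^{g-1}(\V_g)$ with $\varphi(y_0)=\varphi(y_1)=0$. It is nonzero because $\kappa_1$ is ample on $\Mb_g$. Also, $X$ is not contained in the boundary, since $\kappa_1^{g-1}$ vanishes on $\M_{h,1}\times\M_{g-h,1}$. As the $\psi$ classes are nef, it follows that
\[
s_h=b_hb_{g-h}\,\varphi(y_h)\ge0\qquad\text{for all }h.
\]

Put $(a,b,c)=(1+t,1-t,-2)$ in \eqref{three} and compare the coefficients of $t^2$. Writing $m=2h-1$ and $n=2g-2h-1$, we get
\[
\sum_{h=2}^{g-2}s_h\Big(2^n(m+1)(m-2)+2g-\tfrac12(m-n)^2\Big)=0 .
\]
Here $m,n\ge3$, so $(m+1)(m-2)\ge4$. Since $s_h=s_{g-h}$, the sum is at least
\[
\sum_{h=2}^{g-2}s_h\Big(2^{m+1}+2^{n+1}+2g-\tfrac12(m-n)^2\Big),
\]
in which every bracket is positive. Hence all $s_h$ vanish. Then $\varphi=0$ by Lemma~\ref{span}, a contradiction.
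\end{proof}

\end{document}
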